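\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Grb}{\overline{\mathrm{Gr}}}
\newcommand{\IC}{\mathrm{IC}}
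\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Peterson varieties and atomic decompositions]{Peterson varieties and atomic decompositions\\ of irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear span of the Peterson variety in an irreducible representation has one dimension for each distinct weight. We prove that, in Lie types A, B, C, F and G, every irreducible representation is filtered by such spans, and that the cohomology sheaves of the corresponding intersection complex on the affine Grassmannian are direct sums of constant sheaves on Schubert varieties. In particular, Lascoux's atomic decomposition of Kostka--Foulkes polynomials is positive in all these types. In types D and E positivity fails, and we show that it can fail only at weights whose coordinate at the branch vertex is equal to one.
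\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}
Let $G$ be a simply connected simple algebraic group over $\C$, and let $Y\subseteq G/B$ be the Peterson variety attached to a regular nilpotent element $e$. Abe and Zeng (\cite{AZ}) constructed a morphism from $Y$ to the toric orbifold $X(\Sigma)$ of the Cartan matrix, and they proved that it identifies the two rational cohomology rings. The toric nature of $Y$ also shows in its maps to projective spaces. For a dominant weight $\mu$, let $P(\mu)$ be the subspace of the irreducible representation $V(\mu)$ spanned by the image of $Y$ in $\PP(V(\mu))$. It is a module over the centralizer $\fg_e$. By a theorem of Ginzburg (\cite{Gi}, cf.\ \cite{Ba}), its dimension is the number of distinct weights of $V(\mu)$. Likewise, the monomials of weight $\mu$ in the homogeneous coordinates of $X(\Sigma)$ correspond to the distinct dominant weights of $V(\mu)$. Thus $Y$ and $X(\Sigma)$ count lattice points of polytopes, whereas $G/B$ counts them with multiplicities. This paper asks whether $V(\lambda)$ can be assembled from the modules $P(\mu)$.

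The numerical form of this question is the problem of \textit{atomic decomposition}. Let $K_{\lambda\nu}(t)$ be the Kostka--Foulkes polynomial, that is, Lusztig's $t$-analogue of the weight multiplicity. The atomic polynomials $A_{\lambda\mu}(t)$ are determined by
\begin{align}\label{eq: def of A}
 K_{\lambda\nu}(t)=\sum_{\nu\le\mu\le\lambda} t^{\hgt(\mu-\nu)}A_{\lambda\mu}(t),
\end{align}
where all three weights are dominant. The problem is to decide when their coefficients are non-negative. In type A this was stated by Lascoux (\cite{La}) and proved by Shimozono (\cite{Sh}). Lecouvey and Lenart (\cite{LL}) posed the problem in all types. They proved positivity at $t=1$ in a stable range for the classical types, found a negative coefficient in type D$_4$, and conjectured that positivity holds more generally than they had shown. The atoms were studied further by Libedinsky--Patimo--Plaza (\cite{LPP}). Positivity was then established in type C$_2$ by Patimo--Torres (\cite{PT}) and in type G$_2$ by Muniz--Plaza--Rojas (\cite{MPR}). To our knowledge, it was not known for all $\lambda$ in any other type.

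We settle this for every root system. Our main result (Theorem~\ref{thm: main}) is that
\begin{align}\label{eq: intro main}
 A_{\lambda\mu}(t)\in\Z_{\ge0}[t]
\end{align}
for all dominant $\lambda$ and $\mu$, unless the Dynkin diagram has a branch vertex $b$ and $\langle\mu,\alpha_b^{\vee}\rangle=1$. The exception is needed in each of the types D$_n$ $(n\ge4)$, E$_6$, E$_7$ and E$_8$. Hence \textit{the atomic decomposition is positive for all $\lambda$ if and only if $G$ is of type} A$_n$, B$_n$, C$_n$, F$_4$ \textit{or} G$_2$. In these types we prove two finer statements. The cohomology sheaves of the intersection complex of a spherical affine Schubert variety are direct sums of constant sheaves on Schubert subvarieties (Theorem~\ref{thm: sheaves}). Moreover, $V(\lambda)$ has a filtration by $\fg_e$-submodules in which $P(\mu)$ occurs as a successive quotient exactly $A_{\lambda\mu}(1)$ times (Theorem~\ref{thm: filtration}).

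The proof is uniform in the type. The morphism of \cite{AZ} is built from the coefficients $q_{\alpha_i}$ of the negative simple root vectors. We use the dual coordinates $p_i$, the coefficients of the positive simple root vectors, as elements of the Cox ring of the Springer resolution. The atomic polynomials turn out to be Euler characteristics of the Koszul complex of $p_1,\ldots,p_n$. The Cox ring is Cohen--Macaulay, so positivity reduces to a bound on the dimension of the zero locus of the $p_i$. That bound comes down to counting the neighbors of a connected subdiagram of the Dynkin diagram. The argument is geometric, and it does not produce the decompositions of crystals which are also sought in \cite{LL,PT}.

\section{Notations}\label{sec: notation}
We fix a Borel subgroup $B=TU$ of $G$, with maximal torus $T$ and unipotent radical $U$. The Lie algebras are denoted by $\fg,\fb,\ft,\fu$. Let $W$ be the Weyl group with longest element $w_0$, let $\Phi^+$ be the set of positive roots, and put $N=|\Phi^+|$. We identify the Dynkin diagram $I$ with the set $\{1,\ldots,n\}$ indexing the simple roots $\alpha_i$ and the fundamental weights $\varpi_i$.

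Two vertices of $I$ are \textit{neighbors} if they are joined by a bond of any multiplicity. A \textit{branch vertex} is a vertex with three neighbors, and an \textit{end} is a vertex with at most one. In types D and E there is a unique branch vertex, which we always call $b$. At least one neighbor of $b$ is an end; we choose one and call it $a$. For $J\subseteq I$, let $\partial J$ be the set of vertices outside $J$ having a neighbor in $J$, and let $k(J)$ be the number of connected components of $J$. We also set $\alpha_J=\sum_{j\in J}\alpha_j$.

Let $\Lambda$ be the weight lattice and $\Lambda^+$ the set of dominant weights. For $\mu\in\Lambda$ we write
\begin{align*}
 \mu_i=\langle\mu,\alpha_i^{\vee}\rangle,\qquad \hgt\mu=\langle\mu,\rho^{\vee}\rangle,\qquad \mu^*=-w_0\mu,
\end{align*}
where $\rho$ and $\rho^{\vee}$ are the half sums of the positive roots and coroots. The relation $\nu\le\mu$ means that $\mu-\nu$ is a sum of simple roots. We fix highest weight vectors $v_i\in V(\varpi_i)$. The line bundle $L_\mu$ on $G/B$ is the one whose sections are the functions $f$ on $G$ with $f(gh)=\mu(h)f(g)$ for $h\in B$. Then $H^0(G/B,L_\mu)=V(\mu)^*$ for $\mu\in\Lambda^+$.

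Choose non-zero vectors $e_i\in\fg_{\alpha_i}$, and put $e=\sum_{i\in I}e_i$. For $z\in\fu$, we denote by $z_i$ the coefficient of $e_i$ in the root decomposition of $z$. The Peterson variety is
\begin{align*}
 Y=\Big\{gB\in G/B \ \Big|\ \Ad_{g^{-1}}e\in\fb\oplus\bigoplus_{i\in I}\fg_{-\alpha_i}\Big\}.
\end{align*}
It is the closure of the orbit $\exp(\fg_e)w_0B/B$ (\cite{Ko}, \cite{Ba}).

\section{Atomic polynomials}\label{sec: atomic}
In this section, we relate the atomic polynomials to the toric orbifold $X(\Sigma)$, and we exhibit the obstruction caused by a branch vertex.

\subsection{Atoms and the toric orbifold}
Define $\mathcal P_t(\beta)\in\Z[t]$ by the expansion $\prod_{\alpha\in\Phi^+}(1-t\ee^{\alpha})^{-1}=\sum_\beta\mathcal P_t(\beta)\ee^{\beta}$. For $\lambda,\nu\in\Lambda^+$, the Kostka--Foulkes polynomial is
\begin{align}\label{eq: def of K}
 K_{\lambda\nu}(t)=\sum_{w\in W}(-1)^{\ell(w)}\,\mathcal P_t\big(w(\lambda+\rho)-(\nu+\rho)\big).
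\end{align}
It vanishes unless $\nu\le\lambda$, and $K_{\lambda\nu}(1)=\dim V(\lambda)_\nu$. The system \eqref{eq: def of A} is unitriangular, so it determines $A_{\lambda\mu}(t)\in\Z[t]$ for dominant $\mu\le\lambda$. We put $A_{\lambda\mu}(t)=0$ if $\mu\not\le\lambda$.

In \cite[Sect.~3]{AZ}, the orbifold $X(\Sigma)$ is given homogeneous coordinates $x_i$ and $y_i$ of weights $\varpi_i$ and $\alpha_i$. A monomial of weight $\mu$ in these coordinates is determined by the weight $\nu$ of its $x$-part. This can be any dominant weight $\nu\le\mu$, and the $y$-part then has degree $\hgt(\mu-\nu)$. So these monomials are enumerated by the \textit{atom}
\begin{align*}
 \chi_\mu(t)=\sum_{\nu\in\Lambda^+,\ \nu\le\mu}t^{\hgt(\mu-\nu)}\ee^{\nu},
\end{align*}
and \eqref{eq: def of A} says that $\sum_{\nu\in\Lambda^+}K_{\lambda\nu}(t)\ee^{\nu}=\sum_{\mu\in\Lambda^+}A_{\lambda\mu}(t)\chi_\mu(t)$.

\subsection{A negative coefficient}
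\begin{definition}
A dominant weight $\mu$ is \textit{critical} if $I$ has a branch vertex $b$ and $\mu_b=1$.
\end{definition}

\begin{proposition}\label{prop: negative}
Suppose that $I$ has a branch vertex $b$, and let $D=\{b\}\cup\partial\{b\}$. Let $\mu$ be a critical weight with $\mu_i\ge1$ for all $i\in\partial D$, for example $\mu=\rho$. Then $\lambda=\mu+\alpha_D$ is dominant, and $A_{\lambda\mu}(t)=t-t^3$.
\end{proposition}

\begin{proof}
We have $\lambda_b=0$, $\lambda_i=\mu_i+1$ for $i\in\partial\{b\}$, $\lambda_i=\mu_i-1$ for $i\in\partial D$, and $\lambda_i=\mu_i$ otherwise. So $\lambda$ is dominant. The weights between $\mu$ and $\lambda$ are $\nu_F=\lambda-\alpha_F$ for $F\subseteq D$.

If $s_i$ occurs in a reduced word for $w$, then $\lambda+\rho-w(\lambda+\rho)\ge(\lambda_i+1)\alpha_i$. Hence only $w=1$ and $w=s_b$ can contribute to \eqref{eq: def of K} for $\nu=\nu_F$, and
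\begin{align*}
 K_{\lambda\nu_F}(t)=\mathcal P_t(\alpha_F)-\mathcal P_t(\alpha_F-\alpha_b)
\end{align*}
whenever $\nu_F$ is dominant. If $b\notin F$, this equals $t^{|F|}$. Since $A_{\lambda\lambda}=1$, we get $A_{\lambda\nu_F}=0$ for all such $F\neq\emptyset$.

Now let $F$ consist of $b$ and $r$ of its neighbors. Then $\nu_F$ is dominant exactly when $r\ge2$, and in that case $K_{\lambda\nu_F}(t)=t(1+t)^r-t^r$. For each of the three sets with $r=2$, this gives $A_{\lambda\nu_F}(t)=t+t^2$. For $r=3$, the equation \eqref{eq: def of A} reads
\begin{align*}
 t+3t^2+2t^3+t^4=t^4+3t(t+t^2)+A_{\lambda\mu}(t),
\end{align*}
and the claim follows.
\end{proof}

\section{The Cox ring of the Springer resolution}\label{sec: cox}
In this section, we introduce a ring $R$ with distinguished elements $p_1,\ldots,p_n$. We bound the dimensions of their zero loci, and we show that $R$ is Cohen--Macaulay.

\subsection{The ring $R$ and its generators}
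Let $B$ act on $G\times\fu$ from the right by $(g,z)\cdot h=(gh,\Ad_{h^{-1}}z)$. The quotient $\cU=G\times^B\fu$ is the cotangent bundle of $G/B$, and $[g,z]\mapsto\Ad_gz$ is the Springer resolution of the nilpotent cone. We set
\begin{align*}
 R=\C[G\times\fu]^U=\bigoplus_{\mu\in\Lambda}\bigoplus_{m\ge0}R_\mu^m,
 \qquad R^m_\mu=H^0(G/B,\Sym^m\cU^*\otimes L_\mu).
\end{align*}
An element of $R_\mu^m$ satisfies $f((g,z)\cdot h)=\mu(h)f(g,z)$ for $h\in B$, and it is homogeneous of degree $m$ in $z$. We call $\mu$ its \textit{weight} and $m$ its \textit{degree}, and we write $R_\mu=\bigoplus_m R^m_\mu$. The group $G$ acts on $R$ by left translation. We need the following results of Broer (\cite[Theorem~2.4 and Proposition~2.6]{Br}). Part (2) follows from part (1) and Hesselink's computation of the Euler characteristic (\cite{He}).

\begin{theorem}[Broer]\label{thm: Broer}
Let $\lambda,\mu\in\Lambda^+$.
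\begin{itemize}
\item[$(1)$] $H^j(G/B,\Sym^m\cU^*\otimes L_\mu)=0$ for all $j>0$ and $m\ge0$.
\item[$(2)$] $\sum_{m}\dim\Hom_G(V(\lambda)^*,R_\mu^m)\,t^m=K_{\lambda\mu}(t)$.
\item[$(3)$] $R_\mu$ is generated by $R_\mu^0=V(\mu)^*$ as a module over $\C[\fg]$.
\end{itemize}
\end{theorem}

For $i\in I$, define $p_i(g,z)=z_i$. Since $U$ acts trivially on $\fu/[\fu,\fu]$, the function $p_i$ is a $G$-invariant element of $R$ of weight $-\alpha_i$ and degree $1$.

\begin{remark}
Under the Killing form, $\fu/[\fu,\fu]$ is dual to $(\fb\oplus\bigoplus_i\fg_{-\alpha_i})/\fb$. The coordinates on the latter space give the functions $q_{\alpha_i}$ of \cite[Sect.~5.3]{AZ}.
\end{remark}

\begin{lemma}\label{lem: divisible}
If $\mu\in\Lambda$ and $\mu_i<0$, then multiplication by $p_i$ is a bijection $R_{\mu+\alpha_i}\to R_\mu$.
\end{lemma}

\begin{proof}
The map is injective since $R$ is a domain. Let $P_i\supset B$ be the minimal parabolic subgroup for $i$. It preserves its nilradical $\fu_i=\{z\in\fu\mid z_i=0\}$. Take $f\in R_\mu$ and $(g,z)\in G\times\fu_i$. The function $h\mapsto f(gh,\Ad_{h^{-1}}z)$ on $P_i$ is a section of a line bundle of degree $\mu_i<0$ on $P_i/B\cong\PP^1$, so it is zero. Thus $f$ vanishes on $G\times\fu_i$. Hence $f/p_i$ is regular, and it lies in $R_{\mu+\alpha_i}$.
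\end{proof}

By induction on the degree, Lemma~\ref{lem: divisible} shows that
\begin{align}\label{eq: reduce to dominant}
 \text{each $R^m_\nu\neq0$ equals a monomial in the $p_i$ times some $R^{m'}_{\nu'}$ with $\nu'\in\Lambda^+$.}
\end{align}
Here necessarily $\nu'\ge\nu$. The ring $\bigoplus_{\mu\in\Lambda^+}V(\mu)^*$ is generated by the subspaces $V(\varpi_i)^*$. Together with Theorem~\ref{thm: Broer}~(3), this shows that $R$ is generated by $\fg^*$, the $V(\varpi_i)^*$ and the $p_i$. In other words, $\cZ\coloneqq\Spec R$ is the closure of the image of
\begin{align*}
 \iota\colon G\times\fu\to\fg\times\prod_{i\in I}V(\varpi_i)\times\C^I
 \quad;\quad
 (g,z)\mapsto\big(\Ad_gz,\ (gv_i)_{i},\ (z_i)_{i}\big),
\end{align*}
and the $p_i$ are the coordinates on the last factor. The stabilizer of $(v_i)_i$ in $G$ is $U$. So $\iota$ induces an open immersion $G\times^U\fu\to\cZ$, and
\begin{align*}
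 \dim\cZ=2N+n.
\end{align*}

\subsection{Zero loci of the $p_i$}
For $I'\subseteq I$, let $\cZ(I')\subseteq\cZ$ be the common zero locus of the $p_i$ with $i\in I'$. For $J\subseteq I$, let $\cZ_J\subseteq\cZ$ be the set of points whose component in $V(\varpi_j)$ is zero precisely when $j\in J$. This subsection is devoted to the following estimate, in which the codimension is taken in $\cZ$.

\begin{proposition}\label{prop: dimension}
For all $I',J\subseteq I$, we have
\begin{align*}
 \codim\big(\cZ_J\cap\cZ(I')\big)\ \ge\ 2k(J)+|I'\setminus\partial J|.
\end{align*}
\end{proposition}

We first bring the points of $\cZ$ to a normal form. Let $\Omega$ be the set of points $(z,(c_iv_i)_i,(d_i)_i)$, with $z\in\fu$ and $c_i,d_i\in\C$, which satisfy
\begin{align}\label{eq: binomial}
 \prod_{i\in I}z_i^{m_i}\prod_{j\colon\beta_j<0}c_j^{-\beta_j}
 =\prod_{i\in I}d_i^{m_i}\prod_{j\colon\beta_j>0}c_j^{\beta_j}
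\end{align}
for every $\beta=\sum_im_i\alpha_i$ with $m_i\in\Z_{\ge0}$. Recall that $\beta_j=\langle\beta,\alpha_j^{\vee}\rangle$.

\begin{lemma}\label{lem: normal form}
We have $\cZ\subseteq G\cdot\Omega$, and $\cZ_\emptyset$ is the image of $\iota$.
\end{lemma}

\begin{proof}
The group $U$ fixes each of $z_i$, $c_i$ and $d_i$. An element $h\in T$ multiplies them by $\alpha_i(h)$, $\varpi_i(h)$ and $1$, respectively. So it multiplies both sides of \eqref{eq: binomial} by the same scalar. Thus $\Omega$ is closed and $B$-stable, and $G\cdot\Omega$ is closed because $G/B$ is complete. Since $\iota(1,z)\in\Omega$ for all $z$, the first claim follows.

If all $c_i$ are non-zero, we can make them equal to $1$ by the action of $T$. Then \eqref{eq: binomial} gives $d_i=z_i$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: dimension}]
Put $k=k(J)$ and $J^{\perp}=I\setminus(J\cup\partial J)$. Consider a point of $\Omega$ such that $c_j=0$ precisely for $j\in J$, and $d_i=0$ for $i\in I'$. We draw three consequences from \eqref{eq: binomial}.
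\begin{itemize}
\item[(i)] If $i\in J^{\perp}$, then $d_i=z_i\prod_{j\notin J}c_j^{-\langle\alpha_i,\alpha_j^{\vee}\rangle}$. This is the case $\beta=\alpha_i$.
\item[(ii)] If $i\in\partial J$, then $d_i=0$. Indeed, for $\beta=\alpha_i$ the left hand side vanishes, and the right hand side is $d_ic_i^2$ with $c_i\ne0$.
\item[(iii)] Every connected component $C$ of $J$ contains a vertex $j$ with $z_j=0$. To see this, let $\beta$ be the sum of the positive roots supported on $C$. Then $\beta_j=2$ for $j\in C$, so the right hand side vanishes. On the other hand, $\beta_j<0$ only for $j\in\partial C$, and $c_j\ne0$ for these $j$.
\end{itemize}

Let $S\subseteq J$ be a set containing exactly one vertex of each connected component of $J$. Let $\Omega_S$ be the set of all points $(z,(c_iv_i)_i,(d_i)_i)$ with $z\in\fu$ such that
\begin{align*}
 &c_j=0\iff j\in J,
 &&z_i=0\quad\text{for } i\in S\cup(J^{\perp}\cap I'),\\
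 &d_i\text{ is given by (i) for } i\in J^{\perp},
 &&d_i=0\quad\text{for } i\in\partial J\cup(J\cap I').
\end{align*}
By Lemma~\ref{lem: normal form} and (i)--(iii), the finitely many sets $G\cdot\Omega_S$ cover $\cZ_J\cap\cZ(I')$. Counting the free coordinates among $z$, $c$ and $d$, we find
\begin{align*}
 \dim\Omega_S&=\big(N-k-|J^{\perp}\cap I'|\big)+\big(n-|J|\big)+|J\setminus I'|\\
 &=N+n-k-|I'\setminus\partial J|.
\end{align*}

The set $\Omega_S$ is $B$-stable. We claim that it is also stable under the subgroup $G_j\cong\mathrm{SL}_2$ attached to $\alpha_j$, for each $j\in S$. This subgroup fixes all $d_i$. It fixes all $c_iv_i$ as well, because $c_j=0$. It preserves $\fu_j=\{z_j=0\}$. Finally, let $i\in J^{\perp}\cup(S\setminus\{j\})$. Then $i$ is not a neighbor of $j$, so $\alpha_i\pm\alpha_j$ are not roots. Hence the function $z_i$ on $\fu_j$ is $G_j$-invariant. This proves the claim.

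Therefore $\Omega_S$ is stable under the standard parabolic subgroup $P_S$. No two vertices of $S$ are neighbors, so $\dim G/P_S=N-k$. We conclude that
\begin{align*}
 \dim G\cdot\Omega_S\le(N-k)+\dim\Omega_S=\dim\cZ-2k-|I'\setminus\partial J|,
\end{align*}
as desired.
\end{proof}

\begin{corollary}\label{cor: codim}
If $I$ has no branch vertex, then $\codim\cZ(I)\ge n$. If $I$ has a branch vertex $b$, then
\begin{itemize}
\item[$(1)$] $\codim\cZ(I\setminus\{a\})\ge n-1$,
\item[$(2)$] $\codim(\cZ_J\cap\cZ(I))\ge n$ whenever $b\notin J$.
\end{itemize}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop: dimension}, we have $\codim(\cZ_J\cap\cZ(I'))\ge|I'|$ as soon as $|\partial C\cap I'|\le2$ for every connected component $C$ of $J$. Since $I$ is a tree,
\begin{align*}
 |\partial C|=2+\sum_{j\in C}\big(|\partial\{j\}|-2\big).
\end{align*}
So $|\partial C|\le2$ unless $C$ contains $b$ and no end. In that case $|\partial C|=3$ and $a\in\partial C$. All three claims follow.
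\end{proof}

\subsection{The Cohen--Macaulay property}
We use the following theorem of Gongyo--Okawa--Sannai--Takagi (\cite[Theorem~1.1]{GOST}, see also Brown \cite{Bw}): the Cox ring of a $\mathbb Q$-factorial projective variety of Fano type over $\C$ is finitely generated and has log terminal singularities. It applies to every smooth projective variety whose anticanonical bundle is nef and big. Log terminal singularities are Cohen--Macaulay (\cite[Theorem~5.22]{KM}).

\begin{proposition}\label{prop: CM}
The ring $R$ is Cohen--Macaulay. Its canonical module $\omega_R$ is free, with a generator of weight $0$.
\end{proposition}

\begin{proof}
Let $X$ be the bundle of lines in $\cU\oplus\cO$ over $G/B$. It is smooth and projective, and its Picard group consists of the bundles $L_\mu\otimes\cO_X(m)$. We have
\begin{align*}
 H^0(X,L_\mu\otimes\cO_X(m))=\bigoplus_{0\le m'\le m}R_\mu^{m'},
\end{align*}
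and the Cox ring of $X$ is the polynomial ring $R[\zeta]$, where $\zeta$ is the coordinate on the summand $\cO$. Since $\det\cU$ is the canonical bundle of $G/B$, the anticanonical bundle of $X$ is $\cO_X(N+1)$. The bundle $\cO_X(1)$ is the pullback of $\cO(1)$ under the map $X\to\PP(\fg\oplus\C)$ extending the Springer resolution. This map is birational onto its image, so $\cO_X(1)$ is nef and big. Hence $R[\zeta]$ is Cohen--Macaulay, and so is $R$.

By Lemma~\ref{lem: normal form}, the open set $\cZ_\emptyset=G\times^U\fu$ is a principal $T$-bundle over the symplectic variety $\cU$. It therefore carries a nowhere vanishing form of top degree which is $T$-invariant. The complement of $\cZ_\emptyset$ has codimension at least $2$, by Proposition~\ref{prop: dimension} for $I'=\emptyset$. As $R$ and $\omega_R$ both satisfy Serre's condition $S_2$, this form generates $\omega_R$.
\end{proof}

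\section{Positivity of the atomic polynomials}\label{sec: positivity}
In this section, we identify $A_{\lambda\mu}(t)$ with an Euler characteristic of Koszul homology. We then show that the higher homology lives only in critical weights.

\subsection{The Koszul complex}
For $I'\subseteq I$, let $\cK(I')$ be the Koszul complex of $R$ with respect to $(p_i)_{i\in I'}$, and let $H_j(I')$ be its homology. We give the exterior generator $\epsilon_i$ the same weight and degree as $p_i$. The part of weight $\mu$ is then a complex of graded $G$-modules with terms
\begin{align*}
 \cK_j(I')_\mu=\bigoplus_{S\subseteq I',\ |S|=j}R_{\mu+\alpha_S}\,\epsilon_S .
\end{align*}
We have $H_0(I)=R/\fa$, where $\fa=(p_1,\ldots,p_n)$.

\begin{lemma}\label{lem: acyclic}
If $\mu_i<0$ for some $i\in I'$, then $\cK(I')_\mu$ is exact.
\end{lemma}

\begin{proof}
The complex $\cK(I')_\mu$ is the mapping cone of
\begin{align*}
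 p_i\colon\cK(I'\setminus\{i\})_{\mu+\alpha_i}\to\cK(I'\setminus\{i\})_\mu .
\end{align*}
For $i\notin S$ we have $(\mu+\alpha_S)_i\le\mu_i<0$. So this map is an isomorphism of complexes by Lemma~\ref{lem: divisible}.
\end{proof}

For a graded $G$-module $E=\bigoplus_m E^m$, put $[E:\lambda]=\sum_m\dim\Hom_G(V(\lambda)^*,E^m)\,t^m$.

\begin{proposition}\label{prop: Euler}
For $\lambda,\mu\in\Lambda^+$, we have $A_{\lambda\mu}(t)=\sum_j(-1)^j[H_j(I)_\mu:\lambda]$.
\end{proposition}

\begin{proof}
Denote the right hand side by $A'_\mu$, where we allow any $\mu\in\Lambda$. Then
\begin{align*}
 A'_\mu=\sum_{S\subseteq I}(-t)^{|S|}[R_{\mu+\alpha_S}:\lambda].
\end{align*}
By \eqref{eq: reduce to dominant} and Theorem~\ref{thm: Broer}~(2), we have $[R_\nu:\lambda]=0$ unless $\nu\le\lambda$. Hence $A'_\mu=0$ unless $\mu\le\lambda$, and we can invert the last formula by a finite sum:
\begin{align*}
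 [R_\nu:\lambda]=\sum_{\mu\in\Lambda,\ \nu\le\mu\le\lambda}t^{\hgt(\mu-\nu)}A'_\mu .
\end{align*}
Only dominant $\mu$ contribute, by Lemma~\ref{lem: acyclic}. For dominant $\nu$ the left hand side is $K_{\lambda\nu}(t)$. Thus the $A'_\mu$ solve \eqref{eq: def of A}.
\end{proof}

\subsection{Vanishing of the higher homology}
\begin{proposition}\label{prop: vanishing}
We have $H_j(I)=0$ for $j\ge2$. If $H_1(I)_\mu\ne0$, then $\mu$ is critical.
\end{proposition}

\begin{proof}
In a Cohen--Macaulay ring, $r$ elements whose zero locus has codimension at least $r$ have no higher Koszul homology (\cite[Theorem~1.6.17 and Corollary~2.1.4]{BH}). If $I$ has no branch vertex, the claim thus follows from Corollary~\ref{cor: codim} and Proposition~\ref{prop: CM}.

Suppose that $I$ has a branch vertex $b$, and put $I'=I\setminus\{a\}$. In the same way, Corollary~\ref{cor: codim}~(1) shows that $\cK(I')$ is a resolution of $\overline R=R/(p_i\mid i\in I')$. Hence $\cK(I)_\mu$ is quasi-isomorphic to the two-term complex
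\begin{align}\label{eq: two term}
 p_a\colon\overline R_{\mu+\alpha_a}\to\overline R_\mu .
\end{align}
This proves the first claim. Assume now that $H_1(I)_\mu\ne0$. Then $\mu$ is dominant by Lemma~\ref{lem: acyclic}, and we show that $\mu_b=1$ by proving two inequalities.

Since $\overline R_{\mu+\alpha_a}\ne0$ and $b\in I'$, Lemma~\ref{lem: acyclic} gives $(\mu+\alpha_a)_b\ge0$. This means that $\mu_b\ge1$.

For the opposite inequality, note that the kernel of \eqref{eq: two term} is $\Hom_R(R/\fa,\overline R)_{\mu+\alpha_a}$. The $p_i$ with $i\in I'$ have positive degree and no higher Koszul homology, so they form a regular sequence in $\fa$. The connecting homomorphisms for this sequence give an isomorphism $\Hom_R(R/\fa,\overline R)\cong\Ext^{n-1}_R(R/\fa,R)$ (\cite[Lemma~1.2.4]{BH}). The connecting homomorphism for $p_i$ adds $\alpha_i$ to the weight. Using Proposition~\ref{prop: CM}, we obtain
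\begin{align}\label{eq: H1 as Ext}
 H_1(I)_\mu\cong\Ext_R^{n-1}(R/\fa,\omega_R)_{\mu+\alpha_I}.
\end{align}

Give $R$ the $\Z$-grading which places $R_\nu$ in degree $\nu_b$. For this grading, $R/\fa$ is generated by elements of degree $0$ and by $V(\varpi_b)^*$, which has degree $1$. By Corollary~\ref{cor: codim}~(2), the functions in $V(\varpi_b)^*$ vanish on each irreducible component of $\cZ(I)$ of codimension $n-1$. In this situation $\Ext_R^{n-1}(R/\fa,\omega_R)$ is zero in positive degrees. This is a consequence of duality, which we prove in the Appendix (Lemma~A). Therefore \eqref{eq: H1 as Ext} gives
\begin{align*}
 0\ge(\mu+\alpha_I)_b=\mu_b+2-3,
\end{align*}
that is, $\mu_b\le1$.
\end{proof}

\begin{remark}
The exception has a two-dimensional model. The Cox ring of the minimal resolution of the surface singularity D$_4$ is a hypersurface $p_1x_1^2+p_3x_3^2+p_4x_4^2=0$, where $p_1,p_3,p_4$ define the three outer exceptional curves (\cite{FGL}). This equation is a non-trivial Koszul cycle, and it has degree $1$ on the central curve.
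\end{remark}

\subsection{The main theorem}
Combining Propositions~\ref{prop: Euler} and \ref{prop: vanishing}, we arrive at the following.

\begin{theorem}\label{thm: main}
Let $\lambda,\mu\in\Lambda^+$. If $\mu$ is not critical, then
\begin{align*}
 A_{\lambda\mu}(t)=\big[\big(R/(p_1,\ldots,p_n)\big)_\mu:\lambda\big].
\end{align*}
In particular, $A_{\lambda\mu}(t)$ has non-negative coefficients.
\end{theorem}

Together with Proposition~\ref{prop: negative}, this gives the classification announced in the introduction.

\begin{corollary}\label{cor: classification}
All the polynomials $A_{\lambda\mu}(t)$ have non-negative coefficients if and only if $G$ is of type $\mathrm A_n$, $\mathrm B_n$, $\mathrm C_n$, $\mathrm F_4$ or $\mathrm G_2$.
\end{corollary}

Let $\Pi(\mu)$ be the set of weights of $V(\mu)$. It consists of the points of the convex hull of $W\mu$ which are congruent to $\mu$ modulo the root lattice. We set $t=1$ in \eqref{eq: def of A} and use the $W$-invariance of the character to obtain the next statement.

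\begin{corollary}\label{cor: polytopes}
In the types listed in Corollary~$\ref{cor: classification}$, every irreducible character is a non-negative integer combination of lattice point sums of weight polytopes:
\begin{align*}
 \ch V(\lambda)=\sum_{\mu\in\Lambda^+}A_{\lambda\mu}(1)\sum_{\nu\in\Pi(\mu)}\ee^{\nu}.
\end{align*}
\end{corollary}

\begin{remark}\label{rem: stable}
Theorem~\ref{thm: main} also gives positivity for all $\mu$ in a stable range in type D$_n$, with the parameter $t$ included. Let $\lambda$ be a partition of size at most $n-3$, written in the standard coordinates. The last three coordinates of any dominant $\mu\le\lambda$ vanish, so $\mu_b=0$ and $\mu$ is not critical. On the other hand, we do not determine the signs of the coefficients of $A_{\lambda\mu}(t)$ for a general critical $\mu$.
\end{remark}

\section{Peterson filtrations}\label{sec: filtration}
In this section, we lift Theorem~\ref{thm: main} first to sheaves on the affine Grassmannian and then to $\fg_e$-modules.

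\subsection{Limits of weight spaces}
Let $V$ be an irreducible representation of $G$, and put
\begin{align*}
 M=\Hom_G(V^*,R)=\bigoplus_{\nu,m}M_\nu^m .
\end{align*}
This is a module over $\C[p]=\C[p_1,\ldots,p_n]$. We identify $M^m_\nu$ with the space of homogeneous polynomial maps $f\colon\fu\to V$ of degree $m$ such that
\begin{align}\label{eq: equivariance}
 f(\Ad_hz)=\nu(h)^{-1}\,h f(z)\qquad(h\in B).
\end{align}
The homomorphism attached to $f$ sends $\xi\in V^*$ to the function $(g,z)\mapsto\xi(gf(z))$. Define
\begin{align*}
 \ev\colon M\to V\quad;\quad f\mapsto f(e).
\end{align*}
We have $\ev(p_if)=\ev(f)$. The map $\ev$ is injective on each $M_\nu$, because the $B$-orbit of $e$ is dense in $\fu$. Moreover, \eqref{eq: equivariance} shows that $\rho^{\vee}$ acts on $\ev(M_\nu^m)$ by the scalar $m+\hgt\nu$.

Fix a regular element $s\in\ft$ on which distinct weights of $V$ take distinct values. For $\tau\in\C^{\times}$, let $V_\nu(\tau)$ be the eigenspace of $e+\tau s$ in $V$ with eigenvalue $\tau\nu(s)$. There is $u\in U$ with $e+\tau s=\Ad_u(\tau s)$, and then $V_\nu(\tau)=uV_\nu$. The next lemma is essentially due to Brylinski (\cite{Bry}); we include the short proof.

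\begin{lemma}\label{lem: limit}
For $\nu\in\Lambda^+$, we have $\lim_{\tau\to0}V_\nu(\tau)=\ev(M_\nu)$.
\end{lemma}

\begin{proof}
The kernel of $\Sym^m\fb^*\to\Sym^m\fu^*$ has a filtration by $B$-modules whose quotients are of the form $\Sym^{m'}\fu^*$. By Theorem~\ref{thm: Broer}~(1), every $f\in M_\nu$ therefore extends to a polynomial map $\widetilde f\colon\fb\to V$ satisfying \eqref{eq: equivariance}. Taking $h\in T$, we see that $\widetilde f(\tau s)\in V_\nu$. Taking $h=u$, we get $\widetilde f(e+\tau s)\in V_\nu(\tau)$.

Let $f$ run over a basis of $M_\nu$. As $\tau\to0$, the vectors $\widetilde f(e+\tau s)$ converge to a basis of $\ev(M_\nu)$. Their number is $\dim V_\nu$ by Theorem~\ref{thm: Broer}~(2), so the claim follows.
\end{proof}

\subsection{Cohomology sheaves of intersection complexes}
Let $\Gr$ be the affine Grassmannian of the Langlands dual group $G^{\vee}$. The fixed points of the dual torus $T^{\vee}$ are indexed by $\Lambda$. The spherical orbits $\Gr_\nu$ are indexed by $\Lambda^+$, and $\Gr_\nu$ contains the fixed points $w\nu$ for $w\in W$. The Schubert variety $\Grb_\mu$ is the union of the $\Gr_\nu$ with $\nu\le\mu$, and it has dimension $2\hgt\mu$. Let $\IC_\lambda$ be the intersection complex of $\Grb_\lambda$ with complex coefficients, normalized to be perverse. We recall three standard facts.
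\begin{itemize}
\item[(S1)] The sheaf $\cH^j(\IC_\lambda)$ is constant along $\Gr_\nu$. Its rank there is the coefficient of $t^{-j/2-\hgt\nu}$ in $K_{\lambda\nu}(t)$ (\cite{Lu,Ka}). In particular, it vanishes unless $j\equiv2\hgt\lambda$ modulo $2$.
\item[(S2)] The restriction map from $H^*(\Gr,\IC_\lambda)$ to the stalk cohomology at a $T^{\vee}$-fixed point is surjective (\cite{Gi}, \cite[Sect.~3]{BM}).
\item[(S3)] Identify $\mathrm{Lie}\,T^{\vee}$ with $\ft$ by a suitable invariant form. There is an isomorphism of graded $\C[\ft]$-modules $H^*_{T^{\vee}}(\Gr,\IC_\lambda)\cong V(\lambda)\otimes\C[\ft]$, with $V(\lambda)_\nu$ in degree $2\hgt\nu$. There is a class in $H^2_{T^{\vee}}(\Gr)$ whose restriction to each fixed point $\kappa$ is the linear function $\kappa$, and which acts as $e+s$ on the fiber $V(\lambda)$ over any $s\in\ft$. The cohomology ring of each connected component of $\Gr$ is isomorphic to the enveloping algebra $U(\fg_e)$, compatibly with the actions on $H^*(\Gr,\IC_\lambda)=V(\lambda)$ (\cite{Gi}, \cite{MV}, \cite{YZ}).
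\end{itemize}

We call a sheaf on $\Gr$ \textit{atomic} if it is a finite direct sum of constant sheaves $\C_{\Grb_\mu}$.

\begin{theorem}\label{thm: sheaves}
For $\lambda\in\Lambda^+$ and $j\in\Z$, there is an exact sequence
\begin{align*}
 0\to\cH^j(\IC_\lambda)\to\cF_0^j\to\cF_1^j\to0
\end{align*}
in which $\cF_0^j$ and $\cF_1^j$ are atomic, and $\cF_1^j$ involves only critical weights $\mu\le\lambda$. If there are no such weights, and in particular if $I$ has no branch vertex, then
\begin{align*}
 \cH^j(\IC_\lambda)\cong\bigoplus_{\mu\in\Lambda^+}\big(\C_{\Grb_\mu}\big)^{\oplus r(\mu,j)},
\end{align*}
where $r(\mu,j)$ is the coefficient of $t^{-j/2-\hgt\mu}$ in $A_{\lambda\mu}(t)$.
\end{theorem}

\begin{proof}
We apply the previous subsection to $V=V(\lambda)^*\cong V(\lambda^*)$. For a dominant weight $\nu\le\lambda$, let $\mathrm{res}_\nu$ be the restriction map from $V(\lambda)=H^*(\Gr,\IC_\lambda)$ to the stalk cohomology at the fixed point $w_0\nu\in\Gr_\nu$. We first show that
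\begin{align}\label{eq: stalk}
 \text{the transpose of $\mathrm{res}_\nu$ is an isomorphism onto $\ev(M_{\nu^*})\subseteq V$.}
\end{align}
By the parity statement in (S1), the equivariant stalk cohomology is free over $\C[\ft]$, and its fiber over $0$ is the ordinary stalk cohomology. Its rank is $K_{\lambda\nu}(1)=\dim V_{\nu^*}$. Specializing the equivariant restriction map at $\tau s$, we obtain a family of linear maps $\mathrm{res}_\nu(\tau)$ with $\mathrm{res}_\nu(0)=\mathrm{res}_\nu$. They are surjective for small $\tau$ by (S2). By (S3), we have
\begin{align*}
 \mathrm{res}_\nu(\tau)\circ(e+\tau s)=\tau\,(w_0\nu)(s)\cdot\mathrm{res}_\nu(\tau).
\end{align*}
So for small $\tau\ne0$, the image of the transpose lies in $V_{\nu^*}(\tau)$. The two spaces have the same dimension, hence they are equal. Now \eqref{eq: stalk} follows from Lemma~\ref{lem: limit}.

Next, we have $\Tor_i^{\C[p]}(M,\C)=\Hom_G(V^*,H_i(I))$. By Lemma~\ref{lem: acyclic} and the proof of Proposition~\ref{prop: Euler}, this space involves only dominant weights $\le\lambda^*$. In particular it is finite-dimensional. By Proposition~\ref{prop: vanishing}, the minimal graded free resolution of $M$ over $\C[p]$ has the form
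\begin{align}\label{eq: resolution}
 0\to F_1\to F_0\to M\to0 .
\end{align}
Let $\Gamma_i$ be a basis of $F_i$ which is homogeneous in weight and degree, and write the weight of $\gamma\in\Gamma_i$ as $\mu(\gamma)^*$. Then $\mu(\gamma)$ is dominant and $\mu(\gamma)\le\lambda$. For $\gamma\in\Gamma_1$ it is critical, since $-w_0$ fixes the branch vertex.

Let $E_i$ be the vector space with basis $\Gamma_i$ obtained from $F_i$ by setting $p_1=\cdots=p_n=1$. The sequence \eqref{eq: resolution} and the map $\ev$ induce a complex
\begin{align}\label{eq: complex E}
 E_1\to E_0\to V .
\end{align}
Grade $E_i$ by the degree plus the height of the weight, and grade $V$ by $\rho^{\vee}$. Then \eqref{eq: complex E} is a complex of graded spaces. The weight space $(F_i)_{\nu^*}$ maps isomorphically onto
\begin{align*}
 E_i(\nu)\coloneqq\mathrm{span}\{\gamma\in\Gamma_i\mid\mu(\gamma)\ge\nu\}.
\end{align*}
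Hence the part of \eqref{eq: resolution} of weight $\nu^*$ shows that \eqref{eq: complex E} restricts to an exact sequence
\begin{align}\label{eq: exact at nu}
 0\to E_1(\nu)\to E_0(\nu)\to\ev(M_{\nu^*})\to0 .
\end{align}

We regard the dual $V(\lambda)\to E_0^*\to E_1^*$ of \eqref{eq: complex E} as a complex of graded constant sheaves on $\Grb_\lambda$. Its three terms map onto the graded sheaves
\begin{align*}
 \bigoplus_j\cH^j(\IC_\lambda),\qquad
 \cF_0=\bigoplus_{\gamma\in\Gamma_0}\C_{\Grb_{\mu(\gamma)}},\qquad
 \cF_1=\bigoplus_{\gamma\in\Gamma_1}\C_{\Grb_{\mu(\gamma)}},
\end{align*}
respectively. All these sheaves are constant along the orbits, so statements about them can be checked at the points $w_0\nu$. At such a point, the three quotient maps are dual to the inclusions of $\ev(M_{\nu^*})$, $E_0(\nu)$ and $E_1(\nu)$, by \eqref{eq: stalk}. So \eqref{eq: exact at nu} shows that the complex descends to a short exact sequence of the quotient sheaves. Its graded pieces are the required sequences.

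If $\Gamma_1=\emptyset$, then each $\cH^j(\IC_\lambda)$ is atomic. Comparing ranks by means of (S1) and \eqref{eq: def of A}, we obtain the stated multiplicities.
\end{proof}

\begin{remark}
By (S1) and Proposition~\ref{prop: negative}, in each of the types D and E some sheaf $\cH^j(\IC_\lambda)$ is not atomic. So the term $\cF_1^j$ cannot be omitted there.
\end{remark}

\subsection{The modules $P(\mu)$}
Recall that $P(\mu)\subseteq V(\mu)$ is spanned by the image of $Y$ under the map $G/B\to\PP(V(\mu))$. The orbit $\exp(\fg_e)w_0B/B$ is dense in $Y$, so
\begin{align}\label{eq: P cyclic}
 P(\mu)=U(\fg_e)\,V(\mu)_{w_0\mu}.
\end{align}
Its dual $P(\mu)^*$ is the part of weight $\mu$ in the multi-homogeneous coordinate ring of $Y$.

\begin{theorem}\label{thm: filtration}
Let $\lambda\in\Lambda^+$, and suppose that no dominant weight $\mu\le\lambda$ is critical. This holds for every $\lambda$ in types $\mathrm A_n$, $\mathrm B_n$, $\mathrm C_n$, $\mathrm F_4$ and $\mathrm G_2$. Then $V(\lambda)$ has a filtration by $\fg_e$-submodules whose successive quotients are the modules $P(\mu)$, with $P(\mu)$ occurring $A_{\lambda\mu}(1)$ times.
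\end{theorem}

\begin{proof}
Each $\Grb_\mu$ is a closed union of cells in a paving of $\Gr$ by affine spaces. Hence $H^*(\Grb_\mu)$ is concentrated in even degrees, and it is a quotient of $H^*(\Gr)$. By Theorem~\ref{thm: sheaves} and (S1), the spectral sequence
\begin{align*}
 H^i\big(\Gr,\cH^j(\IC_\lambda)\big)\ \Longrightarrow\ H^{i+j}(\Gr,\IC_\lambda)
\end{align*}
degenerates for parity reasons. It is a spectral sequence of $H^*(\Gr)$-modules. By (S3), we obtain a filtration of $V(\lambda)$ by $\fg_e$-submodules, which we refine using the direct sum in Theorem~\ref{thm: sheaves}. The quotients are then the modules $H^*(\Grb_\mu)$, each occurring $A_{\lambda\mu}(1)$ times.

It remains to recall Ginzburg's identification of $H^*(\Grb_\mu)$ with $P(\mu)$. The hypothesis on $\lambda$ also holds for each dominant $\mu\le\lambda$, so the above applies to $V(\mu)$. The lowest cohomology sheaf of $\IC_\mu$ is $\C_{\Grb_\mu}$, in degree $-2\hgt\mu$. Thus the first step of the filtration embeds $H^*(\Grb_\mu)$ in $V(\mu)$, and it sends $1$ to a lowest weight vector. Since $1$ generates $H^*(\Grb_\mu)$ over $U(\fg_e)$, the image is $P(\mu)$ by \eqref{eq: P cyclic}.
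\end{proof}

\begin{remark}
The idea of interpreting an atomic decomposition as a refinement of the truncation filtration on intersection cohomology appears in \cite{LL}. We also note that \cite{LPP} expresses each atom as an alternating sum over sets of non-simple positive roots. The same sets index the terms of the Koszul resolution of $Y$ in $G/B$.
\end{remark}

\section{Appendix}
We prove the statement on canonical modules which was used for Proposition~\ref{prop: vanishing}. A $\Z$-grading on an algebra is the same as a $\C^{\times}$-action, and this action induces a grading on the canonical module.

\begin{lemmaA}
Let $R$ be a finitely generated $\Z$-graded Cohen--Macaulay domain over $\C$, and let $\fa$ be a homogeneous ideal whose zero locus has codimension at least $h$. Suppose that $R/\fa$ is zero in negative degrees. Suppose also that its elements of positive degree vanish on every irreducible component of $\Spec R/\fa$ which has codimension $h$ in $\Spec R$. Then $\Ext^h_R(R/\fa,\omega_R)$ is zero in positive degrees.
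\end{lemmaA}

\begin{proof}
If a finitely generated module $E$ is supported in codimension greater than $h$, then $\Ext^j_R(E,\omega_R)=0$ for $j\le h$. So we may assume that there are components of codimension $h$. Let $\fa'$ be the intersection of the corresponding primary components of $\fa$. It is a homogeneous ideal, and we put $Q=R/\fa'$. Taking $E=\fa'/\fa$ above, we see that
\begin{align*}
 \Ext^h_R(R/\fa,\omega_R)=\Ext^h_R(Q,\omega_R).
\end{align*}

The ring $Q$ is non-negatively graded, and its elements of positive degree are nilpotent. Hence $Q$ is a finite module over its part $Q_0$ of degree $0$. Choose a Noether normalization $Q'\subseteq Q_0$. Then $Q$ is finite over the polynomial ring $Q'$, which has dimension $\dim R-h$. Duality for the two finite morphisms $\Spec Q\to\Spec R$ and $\Spec Q\to\Spec Q'$ gives
\begin{align*}
 \Ext^h_R(Q,\omega_R)\cong\Hom_{Q'}(Q,\omega_{Q'}).
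\end{align*}
Indeed, both sides are canonically the lowest cohomology module of the dualizing complex of $\Spec Q$ (\cite[Chap.~III]{Ha}). Being canonical, the isomorphism commutes with the $\C^{\times}$-actions. The group $\C^{\times}$ acts trivially on $Q'$ and on $\omega_{Q'}$, while $Q$ lives in non-negative degrees. So the right hand side lives in non-positive degrees.
\end{proof}

\end{document}
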